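\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\S}{\mathbb S}
\renewcommand{\H}{\mathbb H}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{V}_n}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Random polytopes and the affine metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edge graph of the convex hull of $m$ uniform random points in an arbitrary convex body in $\R^n$ is shown to have expected diameter at most $c_n m^{1/(n+1)}$. For smooth bodies, the rescaled graph converges to the boundary equipped with Blaschke's affine metric, both as a metric measure space and in the sense of Laplace eigenvalues. This gives the exact asymptotics of the diameter, an affine isodiametric inequality and a spectral characterization of ellipsoids in $\R^3$. Weighted versions yield the corresponding results in spherical, hyperbolic and Hilbert geometry.

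\bigskip\noindent
{\footnotesize 2020 AMS subject classification: Primary 52A22; Secondary 52A55, 52B05, 53A15, 60D05, 60K35.}
\end{abstract}
\bigskip

Let $K$ be a convex body in $\R^n$ and let $K_m$ be the convex hull of $m$ independent points with a positive continuous density $\phi$ on $K$. B\"or\"oczky, Fodor and Hug \cite{BFH}, extending a theorem of Sch\"utt \cite{Schuett}, proved that the number of vertices satisfies
\begin{equation}\label{eqn:vertices}
\lim_{m\to\infty}\E f_0(K_m)\,m^{-\frac{n-1}{n+1}}=\beta_n\int_{\bd K}H_{n-1}(K,x)^{\frac1{n+1}}\phi(x)^{\frac{n-1}{n+1}}\,dx,
\end{equation}
where $H_{n-1}$ is the generalized Gauss--Kronecker curvature and $\beta_n>0$. With $\phi$ replaced by $1$, the integral is the \emph{affine surface area} of $K$. Besau, Ludwig and Werner \cite{BLW} showed that weighted integrals of this kind are the \emph{floating areas} of spherical, hyperbolic and Hilbert geometry, and that they govern floating bodies and polytopal approximation there.

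For smooth $K$, the integral in \eqref{eqn:vertices} is the volume of a Riemannian metric on $\bd K$. For constant $\phi$, this is a multiple of the Blaschke metric of affine differential geometry, which Gruber \cite{Gruber} used in the study of best approximation. We prove that the whole metric, and not only its volume, is encoded in the graph formed by the vertices and edges of $K_m$. We also bound the diameter of this graph for every convex body, without any assumption on the boundary.

The closest earlier results concern rotation invariant distributions. Borgwardt \cite{Borgwardt} estimated the number of edges of planar shadows of random polyhedra. For points on the unit sphere, Glisse, Lazard, Michel and Pouget \cite{GLMP} bounded all shadows of the convex hull in $\R^3$, and Bonnet, Dadush, Grupel, Huiberts and Livshyts \cite{BDGHL} showed that the hull and its polar have diameter of order $m^{1/(n-1)}$. We know of no earlier sharp bound for general convex bodies, and of no limit theorem for the diameter.

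Several tools are taken from other work. Paths that stay in a cap, and a union bound over curves of normal vectors, are used in \cite{BDGHL}. The paraboloid as local model comes from \cite{CSY,CY}. Time constants and correctors for Delaunay graphs are studied in \cite{VW,Rousselle,Faggionato}, and eigenvalues of random geometric graphs in \cite{GGHS,AV}. The bound for general bodies rests on an estimate for the caps that define the floating body, combined with a maximal function along segments of normal vectors.

Section~\ref{sec:euclid} states the Euclidean results. They are transferred to non-Euclidean geometries in Sections~\ref{sec:forms} and~\ref{sec:hilbert}. The remaining sections contain the proofs.

\section{Graphs of random polytopes in $\R^n$}\label{sec:euclid}

Throughout, $n\ge3$, and $\cK(\R^n)$ is the set of compact convex sets with interior points. Let $x_1,x_2,\dots$ be independent with density $\phi$ on $K\in\cK(\R^n)$, and let $K_m$ be the convex hull of $x_1,\dots,x_m$. For vertices $z,z'$ of $K_m$, let $\dist(z,z')$ be the least number of edges in a path that joins them. The maximum of these numbers is $\diam K_m$.

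\subsection{General convex bodies}

\begin{theorem}\label{thm:general}
Let $K\in\cK(\R^n)$ and $b^{-1}\le\Vol(K)\,\phi\le b$ on $K$. Then
\[
\E\diam K_m\le c\,m^{\frac1{n+1}}
\]
for all $m$, where $c$ depends only on $n$ and $b$. If the affine surface area of $K$ is zero, then $\E\diam K_m=o(m^{1/(n+1)})$.
\end{theorem}

The proof is in Section~\ref{sec:general}. The next theorem shows that the exponent cannot be lowered.

\subsection{The affine metric}

Call $K$ \emph{smooth} if $\bd K$ is of class $C^{2,\alpha}$ for some $\alpha>0$ and has positive curvature. Let $\II$ be the second fundamental form of $\bd K$, and for a positive function $\phi$ set
\begin{equation}\label{eqn:metric}
g_\phi=\Big(\frac{\phi^2}{H_{n-1}(K,\cdot)}\Big)^{\frac1{n+1}}\,\II .
\end{equation}
This is the unique metric conformal to $\II$ whose volume element $d\vol_\phi$ is the integrand in \eqref{eqn:vertices}. The \emph{Blaschke metric} is $g_1$. Write $d_\phi$ for the geodesic distance of $g_\phi$, and $\pi(x)$ for a point of $\bd K$ nearest to $x\in K$.

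\begin{theorem}\label{thm:metric}
There is $\tau_n>0$ with the following property. If $K$ is smooth and the density $\phi$ is positive and H\"older continuous on $K$, then almost surely
\[
\lim_{m\to\infty}\ \max_{z,z'}\Big|\,m^{-\frac1{n+1}}\dist(z,z')-\tau_n\,d_\phi\big(\pi(z),\pi(z')\big)\Big|=0,
\]
and $m^{-\frac{n-1}{n+1}}\sum_z\delta_{\pi(z)}$ converges weakly to $\beta_n\vol_\phi$. Here $z,z'$ run through the vertices of $K_m$. In particular, almost surely
\[
\lim_{m\to\infty}m^{-\frac1{n+1}}\diam K_m=\tau_n\diam(\bd K,g_\phi).
\]
\end{theorem}

Thus the rescaled graphs converge to $(\bd K,\tau_nd_\phi,\beta_n\vol_\phi)$ in the measured Gromov--Hausdorff sense. Whether the rescaled diameter has a limit for every convex body is left open.

For $\phi=1/\Vol(K)$ we have $g_\phi=\Vol(K)^{-2/(n+1)}g_1$. So Theorems~\ref{thm:general} and~\ref{thm:metric} and Fatou's lemma give an isodiametric counterpart of the affine isoperimetric inequality.

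\begin{corollary}
There is a constant $c_n$ such that $\diam(\bd K,g_1)\le c_n\Vol(K)^{\frac1{n+1}}$ for all smooth $K\in\cK(\R^n)$.
\end{corollary}

\subsection{Eigenvalues}

The Laplacian of $K_m$ maps a function $f$ on the vertices to the function $z\mapsto\sum_{z'\sim z}(f(z)-f(z'))$, where the sum is over the neighbors of $z$. Let $0=\lambda_0(K_m)<\lambda_1(K_m)\le\dots$ be its eigenvalues. Let $\lambda_j(g_\phi)$ be the eigenvalues of the Laplace--Beltrami operator of $g_\phi$, numbered in the same way.

\begin{theorem}\label{thm:spectrum}
There is $\sigma_n>0$ such that, under the assumptions of Theorem~\ref{thm:metric}, almost surely
\[
\lim_{m\to\infty}m^{\frac2{n+1}}\lambda_j(K_m)=\frac{\sigma_n}{\beta_n}\,\lambda_j(g_\phi)\qquad\text{for every }j.
\]
\end{theorem}

Theorems~\ref{thm:metric} and~\ref{thm:spectrum} are proved in Sections~\ref{sec:local} and~\ref{sec:global}. The constants $\tau_n$ and $\sigma_n$ are defined there, but we do not know their values.

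\begin{corollary}
Let $K\in\cK(\R^3)$ have $C^\infty$ boundary with positive curvature, and let $\phi$ be constant. Then almost surely
\[
\lim_{m\to\infty}f_0(K_m)\,\lambda_1(K_m)\le8\pi\sigma_3,
\]
with equality if and only if $K$ is an ellipsoid.
\end{corollary}

\begin{proof}
The limit is $\sigma_3\lambda_1(g_1)\vol_1(\bd K)$. By Hersch's theorem \cite{Hersch}, this is at most $8\pi\sigma_3$, with equality exactly if $g_1$ has constant curvature. Ellipsoids have this property.

Conversely, dilate $K$ so that the curvature is $1$. We use the following facts from \cite{LSZH}. The affine mean curvature $S$ and the Pick invariant $J\ge0$ satisfy $S+J=1$. The conormal field $U$ vanishes nowhere, has mean zero and satisfies $\Delta U=-2SU$. Since $\lambda_1(g_1)=2$, we get $2\int|U|^2\le\int|\nabla U|^2=2\int(1-J)|U|^2$. Hence $J=0$, and $\bd K$ is a quadric.
\end{proof}

\section{Spherical and hyperbolic space}\label{sec:forms}

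Let $K$ be a convex body in $\H^n$ or in an open hemisphere of $\S^n$, and let $K_m$ be the convex hull of $m$ uniform points in $K$. If $K$ is smooth, define $g_K=H_{n-1}^{-1/(n+1)}\,\II$, where the curvature and the second fundamental form are those of the ambient space. The volume of $g_K$ is the floating area of $K$.

\begin{theorem}
If $K$ is contained in a ball of radius $R$, where $R<\pi/2$ in the spherical case, then $\E\diam K_m\le c\,m^{1/(n+1)}$ with $c$ depending only on $n$ and $R$. If $K$ is smooth, then the conclusions of Theorems~\ref{thm:metric} and~\ref{thm:spectrum} hold with $\vol_n(K)^{-2/(n+1)}g_K$ in place of $g_\phi$.
\end{theorem}

\begin{proof}
Apply the gnomonic projection from the center of the ball. It preserves the graph of $K_m$, and it maps $\vol_n$ to the measure with density $\psi=(1\pm|x|^2)^{-(n+1)/2}$. It also preserves hyperplanes, and therefore the conformal class of $\II$. By the transformation rules in \cite[Sections 2 and 3]{BLW}, it maps the volume element of $g_K$ to that of $g_\psi$. So it maps $g_K$ to $g_\psi$. Now use the results of Section~\ref{sec:euclid} with $\phi=\psi/\vol_n(K)$.
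\end{proof}

\section{Hilbert geometries}\label{sec:hilbert}

Let $C\in\cK(\R^n)$, and let $\psi_C$ be the density of the Busemann or the Holmes--Thompson volume $\vol_C$ of the Hilbert geometry in $C$. The Finsler norm depends locally Lipschitz continuously on the base point, so $\psi_C$ is positive and locally Lipschitz. Section~\ref{sec:euclid} therefore gives the following result.

\begin{theorem}
Let $K$ be a convex body in the interior of $C$, and choose the points uniformly in $K$ with respect to $\vol_C$. Then $\E\diam K_m=O(m^{1/(n+1)})$. If $K$ is smooth, then the conclusions of Theorems~\ref{thm:metric} and~\ref{thm:spectrum} hold with the metric $\vol_C(K)^{-2/(n+1)}g_{\psi_C}$.
\end{theorem}

The volume of $g_{\psi_C}$ is the floating area $\Omega_C(K)$ introduced in \cite{BLW}.

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

From now on, $d=n-1$ and $k=n+1$. In this section, $c$ denotes constants that depend only on $n$ and $b$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable with $p=2dk$. We may assume that $m\ge2$. After an affine map, $K$ has volume $1$ and lies in the ball of radius $c$ about the origin.

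Let $h_K$ be the support function of $K$. For $u\ne0$, put
\[
a_u(x)=h_K(u)-u\cdot x,\qquad C(u,t)=\{x\in K:a_u(x)\le t\},
\]
and define $w(u)$ by $\Vol(C(u,w(u)))=1/m$. The caps $C(u,w(u))$ are those that are removed to form the floating body of $K$ with parameter $1/m$. By convexity, $\Vol(C(u,\lambda t))\le\lambda^n\Vol(C(u,t))$ for $\lambda\ge1$.

For fixed $u$, there is almost surely a unique vertex $z(u)$ of $K_m$ that minimizes $a_u$. Every other vertex is joined to $z(u)$ by a path along which $a_u$ decreases. Say that $u'$ is \emph{near} $u$ if
\[
a_{u'}\le2a_u+w(u)\quad\text{and}\quad a_u\le2a_{u'}+w(u)\quad\text{on }K.
\]

\begin{lemma}\label{lem:near}
For each $u$ there is a random variable $Z(u)$ with $\|Z(u)\|_p\le c$ such that $\dist(z,z(u))\le Z(u)$ whenever the vertex $z$ minimizes $a_{u'}$ for some $u'$ near $u$.
\end{lemma}

\begin{proof}
Let $t=\max\{a_u(z(u)),w(u)\}$, and let $Z(u)$ be the number of sample points in $C(u,7t)$. For $z$ as in the statement,
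\[
a_u(z)\le2a_{u'}(z(u))+w(u)\le4a_u(z(u))+3w(u)\le7t.
\]
So a decreasing path from $z$ to $z(u)$ stays in $C(u,7t)$.

Let $r\ge1$, and let $C(u,t_r)$ have volume $\min\{r/m,1\}$. This cap is empty with probability at most $e^{-r/b}$. If it is not empty, then $Z(u)$ is at most the number of points in $C(u,7t_r)$, which is binomial with mean at most $7^nbr$. Hence $Z(u)$ has exponential tails.
\end{proof}

We restrict the normal vectors to the facet $Q_0=[-1,1]^d\times\{1\}$ of the cube. The next lemma shows that few caps are thin.

\begin{lemma}\label{lem:thin}
If $Q\subset Q_0$ is a $d$-dimensional cube of side length $\varrho$ and $0<\gamma\le7/4$, then
\[
\frac1{|Q|}\int_Qw(u)^{-\gamma}\,du\le c\,\big(m\varrho^{-d/2}\big)^{2\gamma/k}.
\]
\end{lemma}

\begin{proof}
Write $x=(\bar x,x_n)$ and $u=(\bar u,1)$, and let $E=\{(x,u)\in K\times Q:a_u(x)\le t\}$. Any two pairs $(x,u),(x',u')\in E$ satisfy $(u-u')\cdot(x-x')\ge-2t$. If they have the same value of $y=\bar x+\bar u/\varrho$, it follows that $|u-u'|^2\le2t\varrho$.

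The point $y$ lies in a set of diameter at most $c$. Given $y$ and $u$, the coordinate $x_n$ lies in an interval of length $t$. So $E$ has measure at most $c\,t\,(t\varrho)^{d/2}$. If $w(u)\le t$, the section of $E$ over $u$ has volume at least $1/m$. Therefore
\[
|\{u\in Q:w(u)\le t\}|\le c\,m\,\varrho^{-d/2}\,t^{k/2}\,|Q|.
\]
Since $\gamma<2\le k/2$, integration gives the claim.
\end{proof}

The function $D(u,u')=\|\dist(z(u),z(u'))\|_p$ satisfies the triangle inequality.

\begin{lemma}\label{lem:segment}
For $u_0,u_1\in Q_0$ and $u_s=(1-s)u_0+su_1$,
\[
D(u_0,u_1)\le c+c\,|u_1-u_0|^{1/2}\Big(\int_0^1w(u_s)^{-3/2}\,ds\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
The function $\zeta(s)=h_K(u_s)$ is convex on $\R$. Its second derivative is a measure $\mu$ of total mass at most $c|u_1-u_0|$. For $s\in[0,1]$, let $r=r(s)$ be the largest number in $(0,1]$ with
\[
\zeta(s+r)+\zeta(s-r)-2\zeta(s)\le w(u_s).
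\]

Fix $x\in K$ and write $a_s=a_{u_s}(x)$. This is a nonnegative convex function of $s$, and $a_{s+r}+a_{s-r}\le2a_s+w(u_s)$. Hence $a_{s'}\le2a_s+w(u_s)$ for $|s'-s|\le r$. If $|s'-s|\le r/2$, apply this bound at $s''=3s-2s'$ and use $a_s\le\frac23a_{s'}+\frac13a_{s''}$. This gives $a_s\le2a_{s'}+w(u_s)$. So for $|s'-s|\le r/2$, the vector $u_{s'}$ is near $u_s$, and $w(u_{s'})\le3w(u_s)$.

By Vitali's lemma, there are finitely many disjoint intervals $I_s=(s-r(s)/6,s+r(s)/6)$ whose threefold dilates cover $[0,1]$. If their number is $N$, then $D(u_0,u_1)\le cN$ by Lemma~\ref{lem:near}. At most four of them have $r(s)=1$.

For each of the others, equality holds in the definition of $r$, so $\mu([s-r,s+r])\ge w(u_s)/r$. The uncentered maximal function $\mu^*$ is then at least $w(u_s)/(2r^2)$ on $I_s$. Thus the integral of $(\mu^*(s')/w(u_{s'}))^{1/2}$ over $I_s\cap[0,1]$ is at least an absolute constant. By H\"older's inequality,
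\[
N\le4+c\Big(\int_0^1(\mu^*)^{3/4}\,ds\Big)^{2/3}\Big(\int_0^1w(u_s)^{-3/2}\,ds\Big)^{1/3}.
\]
The weak type $(1,1)$ inequality gives $\int_0^1(\mu^*)^{3/4}\le c\mu(\R)^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $Q$ be a dyadic subcube of $Q_0$ of generation $j$, and let $A(Q)$ be the mean of $D$ over $Q\times Q$. If $u_0,u_1$ are independent and uniform in $Q$, then $u_s$ has density at most $2^d/|Q|$. So Lemmas~\ref{lem:segment} and~\ref{lem:thin} give
\begin{equation}\label{eqn:mean}
A(Q)\le c+c\,2^{-j/2}\Big(\frac1{|Q|}\int_Qw^{-3/2}\Big)^{1/3}\le c+c\,(2^{-j}m)^{1/k}.
\end{equation}
Choose $u_Q\in Q$ such that the mean of $D(u_Q,\cdot)$ over $Q$ is at most $A(Q)$. If $Q'$ is the parent of $Q$, averaging the triangle inequality over $Q$ shows that
\[
D(u_Q,u_{Q'})\le A(Q)+2^dA(Q').
\]

On $Q_0$ we have $w\ge1/(cm)$ and $|a_u-a_{u'}|\le c|u-u'|$. Hence there is a generation $J$ with $2^J\le cm$ in which all points of a cube $Q$ are near $u_Q$. Every vertex with a normal vector in $Q_0$ then has distance at most
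\[
\max_{Q\text{ of generation }J}Z(u_Q)+\sum_{j=1}^J\ \max_{Q\text{ of generation }j}\dist\big(z(u_Q),z(u_{Q'})\big)
\]
from $z(u_{Q_0})$. The expected maximum of $2^{jd}$ random variables is at most $2^{jd/p}=2^{j/(2k)}$ times their largest $L^p$ norm. So the expectation of this bound is at most
\begin{equation}\label{eqn:series}
c\sum_{j=0}^J2^{j/(2k)}\big(1+(2^{-j}m)^{1/k}\big)\le c\,m^{1/k}.
\end{equation}
The same argument applies to each of the $2n$ facets of the cube, and adjacent facets have a normal vector in common. This proves the first statement.

Now let the affine surface area be zero. It equals the integral over $\S^{n-1}$ of the power $n/k$ of the product of the generalized principal radii of curvature \cite{Hug}. So for almost all $u\in Q_0$, the restriction of $h_K$ to $Q_0$ has a singular second derivative at $u$. For a unit eigenvector $e$ and $r>0$, the width of $C(u,t)$ in direction $e$ is at most
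\[
\frac{h_K(u+re)+h_K(u-re)-2h_K(u)+2t}{r}.
\]
Taking for $r$ a large multiple of $\sqrt t$, we see that this width is $O(\sqrt t)$ as $t\to0$, and $o(\sqrt t)$ if the eigenvalue is zero. Thus $\Vol(C(u,t))=o(t^{k/2})$, and $m^{2/k}w(u)\to\infty$ almost everywhere.

By Lemma~\ref{lem:thin} with $\gamma=7/4$, the functions $(m^{2/k}w)^{-3/2}$ are uniformly integrable. So \eqref{eqn:mean} gives $A(Q)=o(m^{1/k})$ for each fixed $Q$. The generations $j>j_0$ contribute at most $c\,2^{-j_0/(2k)}m^{1/k}+c\,m^{1/(2k)}$ to \eqref{eqn:series}, and the second statement follows.
\end{proof}

\section{The paraboloid model}\label{sec:local}

Let $K$ and $\phi$ be as in Theorem~\ref{thm:metric}, with common H\"older exponent $\alpha\le1$. Constants $c$ may now depend on $K$, on $\phi$ and on fixed exponents. Put $\eps=m^{-1/k}$ and $L=\log m$.

We replace the sample by a Poisson process $\eta$ with intensity $m\phi$. An event holds \emph{with overwhelming probability} if it fails with probability $O(m^{-s})$ for every $s$. The process has exactly $m$ points with probability at least $1/(c\sqrt m)$. So, by the Borel--Cantelli lemma, such an event almost surely holds for $\{x_1,\dots,x_m\}$ for all large $m$.

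\subsection{Local estimates}

We treat two models together.
\begin{itemize}
\item[(K)] Here $M=\bd K$ carries the distance $\rho=d_\phi/\eps$, and $a_y(x)=(y-x)\cdot n_K(y)/\eps^2$, where $n_K(y)$ is the outer unit normal at $y\in M$.
\item[($\Pi$)] Here $\eta$ has intensity $1$ on $\Pi=\{(v,h)\in\R^d\times\R:h\ge|v|^2/2\}$. The space $M=\R^d$ carries the Euclidean distance $\rho$. We put $\pi(v,h)=v$ and $a_y(v,h)=h-y\cdot v+|y|^2/2$.
\end{itemize}
In this section, balls, volumes and gradients refer to $\rho$. In both models,
\begin{equation}\label{eqn:caps}
\rho(\pi(x),y)^2\le c\,a_y(x),\qquad a_{y'}(x)\le2a_y(x)+c\,\rho(y,y')^2,
\end{equation}
and the expected number of points in the cap $\{a_y\le r^2\}$ lies between $r^k/c$ and $cr^k$. This holds for $1\le r\le1/\eps$ in (K), by comparison with inner and outer tangent balls, and for all $r\ge1$ in ($\Pi$).

Let $F(y)$ be the set of points of $\eta$ that minimize $a_y$. These sets are the vertex sets of the faces of the convex hull of $\eta$, and almost surely all faces are simplices. For fixed $y$, the set $F(y)$ is almost surely a single point $z(y)$. The \emph{cell} of a vertex $z$ is $\{y:z\in F(y)\}$. It is path connected, and it is convex in ($\Pi$).

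A \emph{chain} of length $N$ is a sequence $y_0,\dots,y_N$ in which consecutive points lie in a common cell. From now on, $D(y,y')$ denotes the least length of a chain from $y$ to $y'$. Then
\begin{equation}\label{eqn:chain}
|D(y,y')-\dist(z,z')|\le1\qquad\text{for }z\in F(y),\ z'\in F(y').
\end{equation}

Fix a large constant $r_0$. Let $T(y)$ be the least integer $r\ge r_0$ such that $\{a_y\le r^2/8\}$ contains a point of $\eta$ and $\{a_y\le r^2\}$ contains at most $r^{k+1}$ points. Let $N(y)$ be the set of points of $\eta$ with $a_y\le T(y)^2$. For $r$ in the above range, the event $T(y)>r$ has probability at most $ce^{-r^2}$, and it depends only on the points in $\{a_y\le r^2\}$.

\begin{lemma}\label{lem:local}
The set $N(y)$ has at most $T(y)^{k+1}$ points and projects into $B(y,cT(y))$. If $\rho(y,y')\le4$, then every point of $F(y')$ is joined to $F(y)$ by a path in $N(y)$.
\end{lemma}

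\begin{proof}
The first statement follows from the definition and \eqref{eqn:caps}. For $z\in F(y)$ and $z'\in F(y')$, the inequalities \eqref{eqn:caps} give
\[
a_y(z')\le2a_{y'}(z)+c\le4a_y(z)+c\le T(y)^2
\]
if $r_0$ is large. Now follow a path from $z'$ along which $a_y$ decreases.
\end{proof}

Choose $Y\subset M$ such that every unit ball contains at least one and at most $c$ points of $Y$. In ($\Pi$), let $Y$ be a multiple of $\mathbb Z^d$. By Lemma~\ref{lem:local}, every vertex and every edge lies in $N(y)$ for some $y\in Y$.

In (K), we have $T\le L$ on $Y$ with overwhelming probability. Moreover, for fixed $s$, for $N\ge1/\eps$ and for a given set $Y_0\subset Y$ with at most $cN$ points,
\begin{equation}\label{eqn:moments}
\sum_{y\in Y_0}T(y)^s\le cN
\end{equation}
with overwhelming probability. To see this, split $Y_0$ into $cL^d$ classes in which the variables $\min\{T(y),L\}$ are independent, and apply Hoeffding's inequality.

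For a function $f$ on the vertices and an oriented edge $e=(z,z')$, write
\[
df(e)=f(z')-f(z),\qquad f(e)=\tfrac12\big(f(z)+f(z')\big).
\]
In sums, each edge occurs once. Let $\cE(f,U)$ be the sum of $df(e)^2$ over the edges whose endpoints project into $U$. We interpolate $f$ by
\[
\tilde f=\sum_{y\in Y}f(z(y))\,\psi_y,
\]
where $(\psi_y)$ is a uniformly Lipschitz partition of unity with $\psi_y$ supported in $B(y,2)$.

Lemma~\ref{lem:local} has the following consequences in a region where $T\le L$ on $Y$. Edges project to pairs of points at distance at most $cL$, and at most $L^c$ of them have an endpoint over a given unit ball. By concatenating the paths of the lemma,
\begin{equation}\label{eqn:crude}
|f(z)-\tilde f(y)|^2\le L^c\,\cE\big(f,B(y,L^c)\big)\qquad\text{if }\rho(\pi(z),y)\le cL.
\end{equation}
The next estimate has no logarithmic loss.

\begin{lemma}\label{lem:poincare}
Let $1\le t<2$. Let $U=U'=M$ in {\rm(K)}, and let $U=B(0,3\ell)$ and $U'=B(0,5\ell)$ in {\rm($\Pi$)}, where we assume that $cT\le\ell$ on $Y\cap U'$. If the mean over $Y\cap U'$ of a sufficiently high power of $T$ is bounded, then for all $f$,
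\[
\Big(\frac1{|U|}\int_U|\nabla\tilde f|^t\Big)^{2/t}\le\frac{c}{|U|}\,\cE(f,U'),\qquad
\Big(\frac1{|U|}\int_U|\tilde f|^t\Big)^{2/t}\le\frac c{|U|}\sum_{\pi(z)\in U'}f(z)^2.
\]
\end{lemma}

\begin{proof}
Place the mass $df(e)^2$ at the projection of an endpoint of each edge over $U'$, and let $\mu^*$ be the maximal function of this measure. For $y\in Y$ and $y'\in U\cap B(y,1)$, Lemma~\ref{lem:local} gives
\[
|\nabla\tilde f(y')|^2\le c\,T(y)^{k+1}\sum_{e\subset N(y)}df(e)^2\le c\,T(y)^{k+1+d}\mu^*(y').
\]
Choose $t/2<s<1$. By the weak type $(1,1)$ inequality, the mean of $(\mu^*)^s$ over $U$ is at most $c(\cE(f,U')/|U|)^s$. H\"older's inequality gives the first estimate. The second follows in the same way from the measure $\sum f(z)^2\delta_{\pi(z)}$.
\end{proof}

We also need the standard Peierls estimate.

\begin{lemma}\label{lem:peierls}
Consider a graph with degrees at most $\Delta$, where $\Delta\ge2$, in which each site is bad with probability at most $p$. Suppose that sites at mutual distances greater than $r$ are independent. If $p$ is small in terms of $\Delta$, $r$ and $\theta>0$, then, with probability at least $1-e^{-N}$, every self-avoiding path with $N$ sites and given starting point has at most $\theta N$ bad sites.
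\end{lemma}

\begin{proof}
There are at most $(2\Delta)^N$ choices of a path and a subset of it. A set of $\theta N$ sites contains at least $\theta N/\Delta^{r+1}$ independent ones.
\end{proof}

\subsection{The constants}

We now work in ($\Pi$). The maps $(v,h)\mapsto(v+y,h+y\cdot v+|y|^2/2)$ preserve $\Pi$ and volume, and they translate $M$. So the model is stationary and mixing. It is also isotropic. Let $\beta$ be the intensity of the projected vertices, which is positive and finite.

For a function $\omega$ on $\R^d$ and a vertex $z=(v,h)$, write $\omega(z)=\omega(v)$. For a fixed large constant $c_0$, let $\mathcal W_\ell$ be the set of functions $\omega(\cdot/\ell)$, where $\omega\ge0$ is supported in $B(0,2)$ and has $C^2$ norm at most $c_0$.

\begin{lemma}\label{lem:paraboloid}
There are $\tau,\sigma>0$ such that, for each $\theta>0$, the following statements hold with probability tending to $1$ as $\ell\to\infty$. In them, $\omega$ ranges over $\mathcal W_\ell$ and $p$ over the unit ball of $\R^d$.
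\begin{itemize}
\item[\rm(a)] Each cap $\{a_y\le\ell\}$ with $|y|\le10\ell$ contains a point of $\eta$.
\item[\rm(b)] For $y,y'\in B(0,3\ell)$, the least length of a chain in $B(0,10\ell)$ from $y$ to $y'$ differs from $\tau|y-y'|$ by at most $\theta\ell$.
\item[\rm(c)] $\big|\sum_z\omega(z)-\beta\int\omega\big|\le\theta\ell^d$.
\item[\rm(d)] There is an $\R^d$-valued function $\chi$ on the vertices, independent of $\omega$ and $p$, with $|\chi|\le\sqrt\ell$ and
\[
\sum_e\omega(e)\big(p\cdot d(v+\chi)(e)\big)^2\le\sigma|p|^2\int\omega+\theta\ell^d.
\]
\item[\rm(e)] For all functions $f$ on the vertices,
\[
\sum_e\omega(e)\,df(e)^2\ge-2\sigma\int f(z(y))\,p\cdot\nabla\omega(y)\,dy-\sigma|p|^2\int\omega-\theta\ell^d-\theta\,\cE\big(f,B(0,5\ell)\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
With probability tending to $1$, we have $T(y)\le\log(\ell+|y|)$ for all $y\in Y$, and by the ergodic theorem the hypothesis of Lemma~\ref{lem:poincare} holds. This gives (a), and it allows us to use \eqref{eqn:crude} with $L=2\log\ell$. Statement (c) follows from the ergodic theorem, since the functions $\omega(\ell\,\cdot)$ are equicontinuous.

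\emph{Proof of} (b). By Lemma~\ref{lem:local}, $\|D(y,y')\|_q\le c(1+|y-y'|)$ for every $q$. Kingman's theorem, stationarity and isotropy give $\tau\ge0$ such that $D(\ell y,\ell y')/\ell\to\tau|y-y'|$ in probability for fixed $y,y'$. Dyadic chaining with $q>d$, as in Section~\ref{sec:general}, shows that
\[
\E\sup\big\{D(\ell y,\ell y')/\ell:\ y,y'\in B(0,11),\ |y-y'|\le\kappa\big\}\le c\kappa^{1-d/q}+o(1).
\]
So the convergence is uniform on $B(0,11)^2$.

To see that $\tau>0$, tile $\R^d$ by cubes of large side length $r$. Call a cube bad if $\{a_y\le r\}$ is empty for some $y$ in its fivefold dilate. Lemma~\ref{lem:peierls} applies if $r$ is large. A cell that meets a good cube has diameter less than $r$. Otherwise it would contain two points of the dilate at distance $r/2$, and both would be within $\sqrt{2r}$ of the projection of its vertex.

Now join the points of a chain from $0$ to $y$ by segments. The resulting polygon meets a self-avoiding path of at least $|y|/(cr)$ cubes, and with probability tending to $1$ as $|y|\to\infty$, half of them are good. Each segment lies in a cell, so it meets at most $3^d$ good cubes. Hence $\tau>0$.

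Finally, suppose that a shortest chain between points of $B(0,3\ell)$ leaves $B(0,10\ell)$. By convexity of the cells, it reaches the boundary of this ball, which takes $(7\tau-o(1))\ell$ steps. This is impossible, since its length is at most $(6\tau+o(1))\ell$.

\emph{Proof of} (d). Consider antisymmetric functions $\xi$ on oriented edges that depend measurably and translation covariantly on $\eta$. Those for which
\[
\|\xi\|^2=\frac12\,\E\sum_{\pi(z)\in[0,1)^d}\ \sum_{z'\sim z}\xi(z,z')^2
\]
is finite form a Hilbert space. By Lemma~\ref{lem:local}, the number and the lengths of the edges that start over a unit cube have moments of all orders. So this space contains $p\cdot dv$, and it contains $d\chi$ for every bounded covariant function $\chi$ on the vertices.

Let $J_p$ be the component of $p\cdot dv$ orthogonal to all such $d\chi$. By isotropy, $\langle J_p,p'\cdot dv\rangle=\langle J_p,J_{p'}\rangle=\sigma\,p\cdot p'$ for some $\sigma\ge0$. Thus there is a bounded covariant $\R^d$-valued function $\chi$ for which $p\cdot d(v+\chi)$ is arbitrarily close to $J_p$, uniformly for $|p|\le1$. The ergodic theorem gives (d).

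To see that $\sigma>0$, let $|p|=1$ and $f=p\cdot v+\chi$ with $\chi$ bounded, real and covariant. The field $f(z(y))-p\cdot y$ is stationary and integrable. So
\[
1=\E\big(f(z(p))-f(z(0))\big)\le\E\sum_{e\subset N(0)}|df(e)|\le c\|df\|.
\]
The last step uses the Cauchy--Schwarz inequality on each unit cube and the tail bound for $T(0)$.

\emph{Proof of} (e). By linearity in $p$, all limits below are uniform in $p$. Write $J=J_p$. By stationarity,
\[
0=\langle J,d\chi\rangle=-\E\sum_{\pi(z)\in[0,1)^d}\chi(z)\sum_{z'\sim z}J(z,z').
\]
Taking for $\chi$ the sign of the inner sum, we see that this sum vanishes at every vertex. Hence $\sum_eJ\,d(\omega f)=0$, and
\[
\sum_e\omega\,df^2\ge2\sum_e\omega J\,df-\sum_e\omega J^2=-2\sum_efJ\,d\omega-\sum_e\omega J^2 .
\]
The last sum is $\sigma|p|^2\int\omega+o(\ell^d)$ by the ergodic theorem. It remains to show that, uniformly in $f$ and $\omega$,
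\begin{equation}\label{eqn:divcurl}
\sum_ef(e)J(e)\,d\omega(e)-\sigma\int f(z(y))\,p\cdot\nabla\omega(y)\,dy=o(\ell^d)\qquad\text{if }\cE\big(f,B(0,5\ell)\big)\le\ell^d.
\end{equation}

Both terms are unchanged if a constant is added to $f$, so let $\tilde f$ have mean zero on $B(0,3\ell)$. By Lemma~\ref{lem:poincare}, with $t$ close to $2$, and Rellich's theorem, the functions $\tilde f(\ell\,\cdot)/\ell$ lie in a fixed compact subset of $L^q(B(0,3))$ for some $q>2$. Define the stationary field
\[
j(y)=\frac12\sum_{\pi(z)\in y+[0,1)^d}\ \sum_{z'\sim z}J(z,z')\,dv(z,z').
\]
It has mean $\sigma p$ and finite moments of all orders less than $2$.

We have $\sum J^2\le c\ell^d$ over $B(0,5\ell)$, and $\int_{B(0,3\ell)}\tilde f^2\le c\ell^{d+2}$. Moreover, $|d\omega(e)-dv(e)\cdot\nabla\omega(y)|\le L^c\ell^{-2}$ when $y$ is within distance $c$ of a projected endpoint of $e$. With \eqref{eqn:crude} and the Cauchy--Schwarz inequality, it follows that the left side of \eqref{eqn:divcurl} equals
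\[
\int\tilde f(y)\,\big(j(y)-\sigma p\big)\cdot\nabla\omega(y)\,dy+O(L^c\ell^{d-1}).
\]
By the ergodic theorem, $j(\ell\,\cdot)$ almost surely converges weakly to $\sigma p$ in $L^{q/(q-1)}(B(0,3))$. Weak convergence is uniform against compact sets of test functions. This proves \eqref{eqn:divcurl}.
\end{proof}

We set $\tau_n=\tau$ and $\sigma_n=\sigma$.

\section{Proofs of Theorems \ref{thm:metric} and \ref{thm:spectrum}}\label{sec:global}

We return to the model (K). Put $\ell=\eps^{-\alpha/(2k+4)}$ and fix a small $\theta>0$. Note that $L^c/\sqrt\ell\to0$ for every $c$.

\subsection{Good points}

For $y\in\bd K$, choose a $g_\phi$-orthonormal basis $e_1,\dots,e_d$ of the tangent space. Use the affine coordinates $(v,h)$ given by
\[
x=y+\eps\sum_{i=1}^dv_ie_i-\eps^2h\,\Big(\frac{H_{n-1}(K,y)}{\phi(y)^2}\Big)^{1/k}n_K(y).
\]
By \eqref{eqn:metric}, this map has Jacobian $1/(m\phi(y))$. In the window $W=\{|v|\le20\ell,\ 0\le h\le200\ell^2\}$, the body is given by $h\ge q(v)$, where $q(0)=0$, $\nabla q(0)=0$ and $D^2q=I+O((\eps\ell)^\alpha)$. The intensity of $\eta$ there is $1+O((\eps\ell)^\alpha)$. Consequently, the law of $\eta\cap W$ is within total variation distance $c(\eps\ell)^\alpha\ell^k=o(1)$ of the corresponding law in ($\Pi$).

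The boundary point over $v$ has slope $\nabla q(v)=v+o(1)$. Through this slope we identify it with a point of the space $M$ of ($\Pi$). Distances and volumes then agree up to factors $1+o(1)$.

If (a) of Lemma~\ref{lem:paraboloid} holds, then in both models the sets $F$ with slopes in $B(0,10\ell)$ are determined by $\eta\cap W$. Indeed, the caps in (a) are convex and do not reach the sides or the top of $W$. Call $y$ \emph{good} if $\eta\cap W$ is contained in $\Pi$, satisfies (a), and satisfies (b)--(e) for the graph formed by these sets $F$. Under the bounds on $T$ above, this graph contains all vertices and edges of the convex hull over $B(0,5\ell)$, in either model. So goodness depends only on $\eta\cap W$, and by Lemma~\ref{lem:paraboloid} its probability tends to $1$ uniformly in $y$.

Let $\{y_j\}$ be a maximal $(\ell/3)$-separated subset of $(\bd K,\rho)$, and call two of its points adjacent if their distance is at most $2\ell$. The degrees are bounded, and windows at graph distance greater than $c$ are disjoint. By Lemma~\ref{lem:peierls} and Hoeffding's inequality, the following statements hold with overwhelming probability.
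\begin{itemize}
\item[(i)] On every self-avoiding path with at least $L^2$ sites, the proportion of bad sites is at most $\theta$.
\item[(ii)] The proportion of bad sites among all $y_j$ is at most $\theta$.
\end{itemize}
We may also assume that $T\le L$ on $Y$. For each pair of points of $Y$, fix a shortest curve between them. We assume \eqref{eqn:moments} for $Y_0=Y$ with $N=\eps^{-d}$, and with $N=1/\eps$ for the set of points of $Y$ within distance $1$ of any one of these curves. The rest of the proof is deterministic, and $\theta$ tends to $0$ along a sequence at the end.

\subsection{Distances}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Let $y,y'\in Y$, and divide the chosen shortest curve into pieces of length $\ell$ and a shorter remainder. Assign to the starting point of each full piece a nearest site $y_j$. These sites form a self-avoiding path. By (b), a piece with a good site is crossed by a chain of length at most $(\tau+2\theta)\ell$.

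By (i), the other pieces have total length at most $c\theta/\eps+cL^2\ell$. We cross them in unit steps, using Lemma~\ref{lem:local}. By \eqref{eqn:moments} and the Cauchy--Schwarz inequality, this takes at most $c\sqrt\theta/\eps$ steps for large $m$. Hence
\[
\eps D(y,y')\le\tau\,d_\phi(y,y')+c\sqrt\theta.
\]

Conversely, a chain of length $N$ from $y$ to $y'$ gives a curve that consists of $N$ arcs, each contained in a cell. Put $w_0=y$. As long as $\rho(w_i,y')>\ell$, let $w_{i+1}$ be the last point of the curve in the closed ball $B(w_i,\ell)$. This produces $w_0,\dots,w_I$ with $I\ge\rho(y,y')/\ell-1$. Consecutive points have distance $\ell$, and all mutual distances are at least $\ell$. So their nearest sites form a self-avoiding path.

For $i<I$, consider the part of the curve from $w_i$ until it first reaches distance $\ell$ from $w_i$. If the site of $w_i$ is good, then by (b) this part meets at least $(\tau-2\theta)\ell$ arcs. The parts follow one another along the curve, so consecutive ones share at most one arc. If $I\ge L^2$, then (i) gives
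\[
N\ge(1-\theta)\,I\,\big((\tau-2\theta)\ell-1\big).
\]
If $I<L^2$, then $d_\phi(y,y')=o(1)$. In both cases,
\[
\eps D(y,y')\ge\tau\,d_\phi(y,y')-c\theta.
\]

Every vertex $z$ is within graph distance $L^c$ of $z(y)$ for some $y\in Y$ with $\rho(\pi(z),y)\le cL$, and $\rho(\pi(z(y)),y)\le cL$ for all $y\in Y$. With \eqref{eqn:chain}, this proves the statements on distances and on the diameter.

For the measure, choose a partition of unity $(\omega_j)$ on $\bd K$ such that $\omega_j\in\mathcal W_\ell$ in the coordinate $v$ at $y_j$. It is obtained by normalizing smooth bump functions of $|v|/\ell$. Evaluating $\omega_j$ at $\pi(z)$ instead of at the coordinate $v$ of $z$ changes its value by $O(1/\ell)$, which is negligible in all sums below.

By (ii), \eqref{eqn:moments} and the Cauchy--Schwarz inequality, for each fixed $s$,
\begin{equation}\label{eqn:bad}
\sum_{y_j\text{ bad}}\ \sum_{y\in Y\cap B(y_j,3\ell)}T(y)^s\le c\sqrt\theta\,\eps^{-d}.
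\end{equation}
Use (c) at the good sites and \eqref{eqn:bad} at the bad ones. For every continuous $G$, this gives
\begin{equation}\label{eqn:measure}
\eps^d\sum_zG(\pi(z))\to\beta\int G\,d\vol_\phi .
\end{equation}
The exceptional probabilities decay faster than any power of $m$, and $f_0(K_m)\le m$. So the expectations converge as well, and $\beta=\beta_n$ by \eqref{eqn:vertices}.
\end{proof}

\subsection{Energies}

From here on, gradients and integrals over $\bd K$ refer to $g_\phi$. For functions on the vertices, put
\[
\mathcal Q_m(f)=\eps^{d-2}\sum_edf(e)^2,\qquad\langle f,f'\rangle_m=\eps^d\sum_zf(z)f'(z).
\]
The eigenvalues of $\mathcal Q_m$ with respect to $\langle\cdot,\cdot\rangle_m$ are $\eps^{-2}\lambda_j(K_m)$.

\begin{lemma}\label{lem:upper}
Let $\mathcal F$ be a finite-dimensional space of $C^2$ functions on $\bd K$. There are linear maps $G\mapsto G_m$ from $\mathcal F$ to the functions on the vertices such that, uniformly for $G\in\mathcal F$ with $|G|\le1$ and $|\nabla G|\le1$,
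\[
\max_z|G_m(z)-G(\pi(z))|\to0,\qquad\mathcal Q_m(G_m)\le\sigma\int|\nabla G|^2+c\sqrt\theta+o(1).
\]
\end{lemma}

\begin{proof}
Let $p_j\in\R^d$ be the gradient of $G$ at $y_j$ in the chosen basis, and let $v_j$ be the coordinate $v$ at $y_j$. Let $\chi_j$ be given by (d) if $y_j$ is good, and let $\chi_j=0$ otherwise. Put
\[
G_m(z)=G(\pi(z))+\eps\sum_j\omega_j(z)\,p_j\cdot\chi_j(z).
\]
The first statement follows from $|\chi_j|\le\sqrt\ell$. Since $|d\omega_j|\le L^c/\ell$, we have, uniformly over all edges,
\[
\eps^{-1}dG_m(e)=\sum_j\omega_j(e)\,p_j\cdot d(v_j+\chi_j)(e)+o(1).
\]
There are at most $c\eps^{-d}$ edges, by \eqref{eqn:moments}. Square, apply Jensen's inequality with the weights $\omega_j(e)$, and sum over $e$. The good sites are estimated by (d), and the bad ones by \eqref{eqn:bad}.
\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that $\langle f_m,f_m\rangle_m$ and $\mathcal Q_m(f_m)$ are bounded along a sequence of values of $m$. Then there are $q>2$ and a subsequence along which $\tilde f_m$ converges in $L^q(\bd K)$ to some $G\in W^{1,2}(\bd K)$, and
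\[
\liminf\mathcal Q_m(f_m)\ge\sigma\int|\nabla G|^2,\qquad\langle f_m,f_m\rangle_m\to\beta\int G^2.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:poincare}, the sequence $\tilde f_m$ is bounded in $W^{1,t}(\bd K)$, where $t<2$ is as close to $2$ as we wish. So a subsequence converges weakly in this space, and strongly in $L^q$ for some $q>2$, to a function $G$.

Let $X$ be a continuous vector field on $\bd K$. After multiplying $X$ and $f_m$ by a common constant, we may assume that $|X|\le1$. At each good site, apply (e) to $f_m/\eps$ with $p=X(y_j)$. By \eqref{eqn:crude}, we may replace $f_m(z(y))$ by $\tilde f_m$ in the integral, with total error $O(L^c\eps^{-d}/\ell)$. Integrate by parts, sum over the good sites and multiply by $\eps^d$.

By (ii), the supports of the omitted functions $\omega_j$ have volume at most $c\theta$. The integral of $|\nabla\tilde f_m|$ over them is therefore at most $c\theta^{1-1/t}$. Letting $m\to\infty$ and then $\theta\to0$, we obtain
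\[
\liminf\mathcal Q_m(f_m)\ge2\sigma\int g_\phi(X,\nabla G)-\sigma\int|X|^2 .
\]
The supremum over $X$ shows that $G\in W^{1,2}$ and gives the first inequality.

Let $G_0$ be a Lipschitz function. Every vertex lies in some $N(y)$ with $y\in Y$. So \eqref{eqn:crude}, \eqref{eqn:moments} and H\"older's inequality give
\[
\eps^d\sum_z\big(f_m(z)-G_0(\pi(z))\big)^2\le c\,\|\tilde f_m-G_0\|_{L^q}^2+L^c\eps^2\,\mathcal Q_m(f_m)+o(1).
\]
Now apply \eqref{eqn:measure} to $G_0^2$, and let $G_0$ tend to $G$ in $L^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
Choose a space $\mathcal F$ of dimension $j+1$ on which the Rayleigh quotient of $g_\phi$ is at most $\lambda_j(g_\phi)$ plus an arbitrarily small number. Lemma~\ref{lem:upper}, \eqref{eqn:measure} and the min--max principle give
\[
\limsup_{m\to\infty}\eps^{-2}\lambda_j(K_m)\le\frac\sigma\beta\,\lambda_j(g_\phi).
\]

Now take a subsequence along which $\eps^{-2}\lambda_j(K_m)$ tends to its lower limit $\lambda$. Choose eigenfunctions for $\lambda_0(K_m),\dots,\lambda_j(K_m)$ that are orthonormal for $\langle\cdot,\cdot\rangle_m$. Apply Lemma~\ref{lem:lower} to them and to their linear combinations. Along a further subsequence, their limits span a space of dimension $j+1$ on which
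\[
\sigma\int|\nabla G|^2\le\lambda\beta\int G^2.
\]
By the min--max principle, $\lambda\ge(\sigma/\beta)\lambda_j(g_\phi)$.
\end{proof}

\end{document}
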